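\documentclass[english,twoside]{article}
\usepackage{cite}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\ham}{Ham}
\DeclareMathOperator{\symp}{Symp}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Ham}{\ham(M,\omega)}
\newcommand{\Symp}{\symp(M,\omega)}
\newcommand{\Sympo}{\symp_0(M,\omega)}

\newtheorem{lema}{Lemma}[section]
\newtheorem{coro}[lema]{Corollary}
\newtheorem{prop}[lema]{Proposition}
\newtheorem*{theoa}{Theorem A}
\newtheorem*{theob}{Theorem B}
\newtheorem*{theoc}{Theorem C}
\newtheorem*{theod}{Theorem D}
\newtheorem*{theoe}{Theorem E}

\title{On abstract actions of locally compact groups by Hamiltonian diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

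\begin{document}
\maketitle

\begin{abstract}
We prove that a locally compact group acting faithfully by Hamiltonian diffeomorphisms on a closed symplectic manifold has an open subgroup which is the commuting product of a compact semisimple Lie group and an abelian group. The action is not assumed to be continuous. In particular, a profinite group with such an action is virtually abelian. We also prove that every action of a semisimple $p$-adic Lie group by symplectomorphisms of a closed manifold has open kernel. For $\mathrm{SO}(3,\Q_p)$, this answers a question left open in work of Shelukhin and Polterovich.
\end{abstract}

\section{Introduction}

Continuous actions of locally compact groups by diffeomorphisms have been understood for a long time: a group that acts faithfully in this way on a connected manifold is a Lie group (see \cite{bm} and \cite{mz}). Much less is known about \emph{abstract} actions, that is, about homomorphisms into groups of diffeomorphisms that are not required to be continuous.

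A classical theorem of van der Waerden (see \cite{vdw}) states that all finite-dimensional unitary representations of a compact, connected, semisimple Lie group are continuous. There is no such rigidity for groups of diffeomorphisms. For example, the field $\Q_p$ embeds in $\C$, so the group $\mathrm{SO}(3,\Q_p)$ embeds in $\mathrm{SO}(3,\C)\simeq \mathrm{PGL}(2,\C)$. It therefore acts faithfully on the sphere $\s^2$, on a closed $6$-manifold preserving a volume form, and on $T^*\s^2$ preserving the symplectic form (see \cite{gc} for other discontinuous actions). Closed symplectic manifolds are expected to be more rigid, and the following question is left open in \cite{sh}: Can $\mathrm{SO}(3,\Q_p)$ act faithfully on a closed symplectic manifold?

Two kinds of partial results are available. K\k{e}dra, Libman, and Martin (see \cite{klm}) used the separability of Hofer's metric to exclude, on every closed symplectic manifold, certain uncountable groups, such as semisimple algebraic groups over uncountable algebraically closed fields. Shelukhin (see \cite{sh}) proved by Floer theory that, on a \emph{symplectically aspherical} manifold, $\Z_p$ has no faithful action that is continuous for Hofer's metric. In an appendix to that paper, Polterovich deduced obstructions to abstract Hamiltonian actions of semisimple $p$-adic groups on those manifolds.

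Our main result applies to all locally compact groups and to all closed symplectic manifolds. Throughout, $(M,\omega)$ is a closed, connected symplectic manifold, and $\Symp$ and $\Ham$ are its groups of smooth symplectic and Hamiltonian diffeomorphisms. Topological groups are Hausdorff. We call a topological group an \emph{abstract subgroup} of a group $H$ if it admits an injective homomorphism into $H$, continuous or not. A group is \emph{virtually abelian} if it has an abelian subgroup of finite index.

\begin{theoa}
Let $G$ be a locally compact group which is an abstract subgroup of $\Ham$. Then $G$ has an open subgroup of the form $SA$, where $S$ is a compact, connected, semisimple Lie group (possibly trivial) and $A$ is an abelian group commuting with $S$.
\end{theoa}

The factor $A$ need not be a Lie group. Indeed, $\Z_p$ is a torsion-free abelian group with the cardinality of the continuum, so it is an abstract subgroup of the circle, and it acts faithfully on $\s^2$ by rotations.

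The structure theory of locally compact groups reduces Theorem A, for the most part, to profinite groups and connected Lie groups. The first of these cases is the heart of the paper.

\begin{theob}
A profinite group which is an abstract subgroup of $\Ham$ is virtually abelian.
\end{theob}

The second case rests on a symplectic version of van der Waerden's theorem. In it, the commutator subgroup $[G,G]$ carries its own Lie group topology.

\begin{theoc}
Let $G$ be a connected Lie group. Every homomorphism from $G$ to $\Ham$ restricts to a smooth action of $[G,G]$. If $G=[G,G]$, then every homomorphism from $G$ to $\Symp$ is a smooth action.
\end{theoc}

From Theorem A we obtain a complete description of the compact groups that occur.

\begin{theod}
A compact group is an abstract subgroup of $\Ham$ for some closed symplectic manifold $(M,\omega)$ if and only if it is an abstract subgroup of the unitary group $\mathrm{U}(n)$ for some $n$.
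\end{theod}

For $p$-adic Lie groups, the same tools handle actions that are neither faithful nor Hamiltonian. This gives a negative answer to the question above.

\begin{theoe}
Let $G$ be a $p$-adic Lie group.
\begin{enumerate}
\item Every homomorphism from $G$ to $\Ham$ has abelian image on some open subgroup.
\item If the Lie algebra of $G$ is perfect, then every homomorphism from $G$ to $\Symp$ has open kernel.
\end{enumerate}
In particular, every homomorphism from $\mathrm{SO}(3,\Q_p)$ to $\Symp$ has finite image, whichever nondegenerate quadratic form is used to define this group.
\end{theoe}

The use of conjugation-invariant norms and commutators to obtain continuity goes back to \cite{vdw}, and has been developed in \cite{dt}, \cite{klm}, \cite{pss}, and \cite{sh}. The theorem of Nikolov and Segal recalled below was combined with such norms in \cite{nst}. We add two ingredients. The first is a chain condition (Proposition \ref{chain}), proved by a Baire argument in the style of the closed graph theorem, which takes the place of Floer theory and needs no hypothesis on $M$. The second is an argument showing that this chain condition forces commutativity in an arbitrary profinite group.

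\section{Preliminary results}

We write $[x,y]=xyx^{-1}y^{-1}$. If $T$ is a profinite group, then $T'$ denotes the closure of $[T,T]$. We will often use that, by Baire's theorem, a closed subgroup of countable index in a compact group has finite index. In particular, an infinite compact group is uncountable.

\subsection{Hofer's norm}

The \emph{Hofer norm} $\|f\|$ of $f\in\Ham$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over all Hamiltonians $H$ whose time-one map is $f$. It has the following properties (see \cite{hofer}, \cite{lm}, and \cite{ms}).
\begin{enumerate}
\item We have $\|fg\|\leq\|f\|+\|g\|$ and $\|f^{-1}\|=\|gfg^{-1}\|=\|f\|$. Hence
$$\|[f,g]\|\leq 2\min\{\|f\|,\|g\|\}.$$
\item For each nonempty open set $O\subset M$ there is $e>0$ such that $\|f\|\geq e$ whenever $f(O)\cap O=\emptyset$. In particular, $\|f^{-1}g\|$ defines a metric, called \emph{Hofer's metric}.
\item This metric is separable. Indeed, the time-one map depends continuously on $H$ when Hamiltonians are given the uniform norm.
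\end{enumerate}

We also recall that the identity component $\Sympo$ is an open normal subgroup of the second countable group $\Symp$, and so has countable index. Its commutator subgroup is contained in $\Ham$ (see \cite{ms}).

\subsection{From Hofer's metric to the $C^1$ topology}

We fix an embedding $M\subset\R^N$, and we view diffeomorphisms of $M$ as maps into $\R^N$.

\begin{lema}\label{pieces}
The group $\Ham$ is the union of a sequence of sets $\mathcal{B}_m$ with the following property. If a sequence $(f_n)$ in $\mathcal{B}_m$ converges to $f\in\Ham$ for Hofer's metric, then $f\in\mathcal{B}_m$ and $f_n\to f$ in the $C^1$ topology.
\end{lema}
\begin{proof}
Let $\mathcal{K}_m$ be the closure in $C^1(M,\R^N)$ of the set of Hamiltonian diffeomorphisms of $C^2$ norm at most $m$. It is compact by the Arzel\`a--Ascoli theorem. The sets $\mathcal{B}_m=\mathcal{K}_m\cap\Ham$ cover $\Ham$.

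Let $(f_n)$ and $f$ be as in the statement, and let $g\in\mathcal{K}_m$ be the $C^1$ limit of a subsequence. Along this subsequence, $f^{-1}f_n$ converges uniformly to $f^{-1}g$. If $f^{-1}g$ moved some point, then a fixed small ball around that point would be displaced by infinitely many of the maps $f^{-1}f_n$. This is impossible by Property (2), because their norms tend to $0$. Thus $g=f$, and the lemma follows from the compactness of $\mathcal{K}_m$.
\end{proof}

The next fact is well known.

\begin{lema}\label{nss}
Some $C^1$ neighborhood of the identity contains no nontrivial group of diffeomorphisms of $M$.
\end{lema}
\begin{proof}
If $f$ is $C^1$-close to the identity, then $f-Id:M\to\R^N$ is $\frac12$-Lipschitz for the Euclidean distance. Suppose that this holds for all iterates of $f$. For $z\in M$ and $v=f(z)-z$, we get
$$|f^{k+1}(z)-f^k(z)-v|\leq \tfrac12|v| \quad\text{for all } k\geq 0.$$
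Summing over $k<n$ gives $|f^n(z)-z|\geq\frac n2|v|$. Since $M$ is bounded, $v=0$.
\end{proof}

\begin{prop}\label{continuity}
Let $G$ be a locally compact group, and let $\rho:G\to\Ham$ be a homomorphism that is continuous for Hofer's metric. Then $\rho$ is continuous for the $C^1$ topology.
\end{prop}
\begin{proof}
The closed sets $\rho^{-1}(\mathcal{B}_m)$ cover $G$, so one of them has an interior point. By Lemma \ref{pieces}, $\rho$ is $C^1$-continuous at that point, and hence everywhere.
\end{proof}

By Lemma \ref{nss}, it follows that a Hofer-continuous homomorphism from $\Z_p$ to $\Ham$ has finite image, on any closed symplectic manifold. We need a variant that does not assume continuity. Given a homomorphism $\rho:G\to\Ham$, we write $\|g\|$ for $\|\rho(g)\|$, and we call $\sup_{x\in X}\|x\|$ the \emph{size} of a subset $X$ of $G$. For subsets of $G$, the words ``open'', ``closed'', and ``dense'' always refer to the topology of $G$.

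\begin{prop}\label{chain}
Let $K$ be a compact group and $\rho:K\to\Ham$ any homomorphism. Let $L_1\supset L_2\supset\cdots$ be closed subgroups of $K$ whose sizes tend to $0$. Then $\rho(L_n)$ is trivial for all large $n$.
\end{prop}
\begin{proof}
We claim that $\rho(gL_n)\subset\mathcal{B}_m$ for some $g\in K$ and some $n,m$. Suppose not. Starting from $g_0=1$ and $n_0=1$, we construct nested cosets $g_mL_{n_m}$ whose images avoid $\mathcal{B}_m$. Given $g_{m-1}L_{n_{m-1}}$, we pick an element $g_m$ of this coset with $\rho(g_m)\notin\mathcal{B}_m$. Since $\mathcal{B}_m$ is closed for Hofer's metric, $\rho(g_mL_{n_m})$ is disjoint from $\mathcal{B}_m$ for a large enough $n_m>n_{m-1}$. By compactness these cosets have a common point, and its image lies in no $\mathcal{B}_m$. This contradiction proves the claim.

Now take any elements $h_j\in L_j$, for $j\geq n$. The maps $\rho(gh_j)$ lie in $\mathcal{B}_m$ and converge to $\rho(g)$ for Hofer's metric. By Lemma \ref{pieces}, $\rho(h_j)\to Id$ in the $C^1$ topology. As the $h_j$ were arbitrary, for large $j$ the whole group $\rho(L_j)$ lies in the neighborhood given by Lemma \ref{nss}.
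\end{proof}

\subsection{Elements of small norm}

We say that a subset $W$ of a group $L$ is \emph{thick} if $L$ is a countable union of sets $E$ satisfying $E^{-1}E\subset W$. Subgroups of countable index are thick. Moreover, for any homomorphism from $L$ to $\Ham$ and any $\varepsilon>0$, the set
$$W_\varepsilon(L):=\{x\in L:\|x\|<\varepsilon\}$$
is thick, because Hofer's metric is separable.

\begin{lema}\label{thick}
Let $W$ be a thick subset of a group $L$.
\begin{enumerate}
\item Every subgroup containing $W$ has countable index in $L$.
\item If $L$ is locally compact, then the closure of $W$ is a neighborhood of $1$.
\end{enumerate}
\end{lema}
\begin{proof}
Each set $E$ in the definition lies in one coset of a subgroup as in (1). In the setting of (2), Baire's theorem shows that some $\overline{E}$ has nonempty interior, and $\overline{E}^{-1}\overline{E}\subset\overline{W}$.
\end{proof}

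\begin{lema}\label{procyclic}
Let $L$ be a profinite group with a homomorphism to $\Ham$, and let $Z$ be a closed normal subgroup. Suppose that $g\in L$ has infinite order modulo $Z$. Then $\overline{\langle g\rangle}$ contains elements of arbitrarily small norm that have infinite order modulo $Z$.
\end{lema}
\begin{proof}
The image of $\overline{\langle g\rangle}$ in $L/Z$ is an infinite procyclic group. It is uncountable, and it has finitely many elements of each finite order. So the elements of finite order modulo $Z$ form a subgroup of uncountable index in $\overline{\langle g\rangle}$, and Lemma \ref{thick} applies.
\end{proof}

\subsection{Results on finite and profinite groups}

Mundet i Riera (see \cite{mundet}) proved that there is a constant $C$, depending on $M$, such that each finite subgroup of $\Ham$ has an abelian subgroup of index at most $C$ generated by at most $\frac12\dim M$ elements. We will use the following consequence.

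\begin{prop}\label{rank}
There is an integer $r\geq1$ such that $\Ham$ contains no copy of $(\Z/p\Z)^{r+1}$, for any prime $p$. Moreover, every locally finite subgroup of $\Ham$ is countable.
\end{prop}
\begin{proof}
The first assertion is immediate. It implies that an abelian subgroup has finitely many elements of each finite order, so periodic abelian subgroups are countable. Finally, a locally finite group all of whose finite subgroups have an abelian subgroup of index at most $C$ is virtually abelian, by the usual inverse limit argument (see \cite[Section 1.K]{kw}).
\end{proof}

The next statement is due to Zelmanov, building on work of Wilson (see \cite{ze} and \cite{wi}).

\begin{prop}\label{zelmanov}
Every periodic profinite group is locally finite. Every infinite profinite group has an infinite abelian subgroup.
\end{prop}

The last one was proved for finite groups by Nikolov and Segal (see \cite[Theorem 1.2]{ns}). It passes to profinite groups because the set of products in question is compact.

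\begin{prop}\label{width}
For each $d\geq 1$ there is an integer $c(d)\geq1$ with the following property. If a profinite group $T$ is topologically generated by $x_1,\ldots,x_d$, then every element of $T'$ is a product of $c(d)$ commutators of the form $[t,x_i^{\pm1}]$, with $t\in T$.
\end{prop}

\section{Abstract subgroups of $\Ham$: particular cases}

We treat in turn solvable profinite groups, arbitrary profinite groups, and connected Lie groups. In the first two subsections, $K$ is a compact group which is an abstract subgroup of $\Ham$. A \emph{profinite subgroup} of $K$ means a closed, totally disconnected one.

\subsection{The case where the group is profinite and solvable}

The main point here is that a profinite subgroup can act on a closed abelian subgroup only through a finite group. If $x\in K$ normalizes a closed abelian subgroup $A$, we write $A$ additively and regard $x$ as an automorphism of $A$. Then
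$$(x-1)A=\{[x,a]:a\in A\}$$
is a closed \emph{subgroup} of size at most $2\|x\|$. We will arrange such subgroups in chains, and apply Proposition \ref{chain} either directly or in the following form.

\begin{lema}\label{minimal}
Let $\mathcal{P}$ be a nonempty family of nontrivial closed subgroups of $K$. There exist $B\in\mathcal{P}$ and $\eta>0$ such that no member of $\mathcal{P}$ contained in $B$ has size at most $\eta$.
\end{lema}
\begin{proof}
Otherwise, $\mathcal{P}$ would contain a decreasing sequence of groups whose sizes tend to $0$, contrary to Proposition \ref{chain}.
\end{proof}

\begin{lema}\label{periodic}
Let $A$ be a closed abelian subgroup of $K$, and let $L$ be a profinite subgroup normalizing $A$. Denote by $C_L(A)$ the centralizer of $A$ in $L$. Then $L/C_L(A)$ is periodic.
\end{lema}
\begin{proof}
Suppose that $x_0\in L$ has infinite order modulo $C_L(A)$. By Lemma \ref{procyclic}, we can choose inductively elements $x_n\in\overline{\langle x_{n-1}\rangle}$ of infinite order modulo $C_L(A)$, with $\|x_n\|<1/n$. The closed groups $A_n=(x_n-1)A$ are nontrivial, and their sizes tend to $0$.

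For a closed subgroup $B$ of $A$, the set of $y\in L$ with $(y-1)A\subset B$ is a closed subgroup of $L$. This follows from the identities
\begin{equation}\label{cocycle}
xy-1=(x-1)y+(y-1) \quad\text{and}\quad y^{-1}-1=-(y-1)y^{-1}.
\end{equation}
Taking $B=A_{n-1}$, we find $A_n\subset A_{n-1}$. This contradicts Proposition \ref{chain}.
\end{proof}

\begin{prop}\label{centralizer}
Let $A$ be a closed abelian subgroup of $K$, and let $L$ be a profinite subgroup normalizing $A$. Then $C_L(A)$ is open in $L$.
\end{prop}
\begin{proof}
Suppose that $L/C_L(A)$ is infinite. By Lemma \ref{periodic} and Proposition \ref{zelmanov}, it has an infinite, closed, periodic abelian subgroup. This subgroup has finite exponent by Baire's theorem, so it contains an infinite closed elementary abelian $p$-group for some prime $p$. Replacing $L$ by the preimage of the latter, we may assume that $L/C_L(A)$ is an infinite elementary abelian $p$-group.

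Apply Lemma \ref{minimal} to the family of closed $L$-invariant subgroups of $A$ on which $L$ acts through an infinite group. We obtain a member $B$ and a number $\eta>0$. Put $Q=L/C_L(B)$, and
$$Q_0:=\{x\in Q: Q \text{ acts on } (x-1)B \text{ through a finite group}\}.$$
Here $(x-1)B$ is invariant because $Q$ is abelian, and $Q_0$ is a subgroup by \eqref{cocycle}. By the choice of $B$, it contains the image of $W_{\eta/2}(L)$. Hence \emph{$Q_0$ has countable index in $Q$}. In particular, $Q_0$ is uncountable.

Let $\widetilde{B}=B\otimes\Z[1/p]$, and let $Q_1$ be the kernel of the action of $Q$ on $\widetilde{B}$. We first check that $Q_1$ is countable. By Proposition \ref{rank}, the groups $B[p^k]=\{b\in B:p^kb=0\}$ are finite. If $x\in Q_1$, the compact group $(x-1)B$ lies in their union. It is then countable, hence finite, and so $x$ belongs to one of the closed subgroups
$$Q^{(k)}:=\{x\in Q:(x-1)B\subset B[p^k]\}.$$
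The map $(x,b)\mapsto(x-1)b$ is continuous on $Q^{(k)}\times B$ and takes finitely many values. As $B$ is compact, a neighborhood of $1$ in $Q^{(k)}$ acts trivially on $B$. Since $Q$ acts faithfully, $Q^{(k)}$ is finite. Thus $Q_1$ is countable.

Let $\mathcal{H}$ be the set of open subgroups of index $p$ in $Q$ that are the stabilizer of some element of $\widetilde{B}$. We claim that each $x\in Q_0$ has the following properties:
\begin{enumerate}
\item[(a)] $x$ belongs to all but finitely many members of $\mathcal{H}$;
\item[(b)] if $x$ belongs to all members of $\mathcal{H}$, then $x\in Q_1$.
\end{enumerate}
Let $R$ be the kernel of the action of $Q$ on $(x-1)B$. It is open, and it acts trivially on $(x-1)\widetilde{B}$. Expanding $(1+(x-1))^p=1$ shows that $p(x-1)$ is a multiple of $(x-1)^2$. Hence, for $v\in\widetilde{B}$,
\begin{equation}\label{square}
(x-1)^2v=0 \quad\text{implies}\quad (x-1)v=0.
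\end{equation}

To prove (a), let $H\in\mathcal{H}$ be the stabilizer of $v$, and suppose that $x\notin H$. The element $(x-1)v$ is fixed by $H$ and by $R$, but not by $x$, in view of \eqref{square}. So $HR\neq Q$, which means that $R\subset H$. Only finitely many subgroups contain $R$, and (a) follows.

To prove (b), suppose that $x\notin Q_1$. By \eqref{square}, $x$ acts nontrivially on $(x-1)\widetilde{B}$, which is a module over the group ring $\Z[1/p][E]$ of the finite group $E=Q/R$. Denoting by $e_H$ the average of the elements of a subgroup $H$, we have in this ring
$$1=e_E+\sum_{[E:H]=p}(e_H-e_E),$$
as one checks on each character of $E$. So the module is spanned by elements fixed by subgroups of index $p$. One of these elements is moved by $x$, and its stabilizer in $Q$ is a member of $\mathcal{H}$ not containing $x$. This proves (b).

Since $Q_0$ is uncountable and $Q_1$ is countable, (b) implies that $\mathcal{H}$ is infinite. We can therefore choose $H_1,H_2,\ldots$ in $\mathcal{H}$ that are the kernels of linearly independent homomorphisms $Q\to\Z/p\Z$. The resulting map $Q\to(\Z/p\Z)^{\N}$ has dense and compact image, so it is onto. By (a), it sends $Q_0$ into the countable group of finitely supported sequences. Hence $Q_0$ has uncountable index in $Q$, a contradiction.
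\end{proof}

We draw two consequences.

\begin{coro}\label{solvable}
Let $T$ be a profinite subgroup of $K$. If $T'$ is virtually abelian, then so is $T$. In particular, solvable profinite subgroups of $K$ are virtually abelian.
\end{coro}
\begin{proof}
Choose an open normal subgroup $U$ of $T$ such that $A=U\cap T'$ is abelian. By Proposition \ref{centralizer}, $V=C_U(A)$ is open. Since $V'\subset A$, the group $V'$ is central in $V$. A maximal abelian subgroup $B$ of $V$ is closed, equals its own centralizer in $V$, and contains $V'$. It is thus normal in $V$, and Proposition \ref{centralizer} shows that $B=C_V(B)$ is open. The second assertion follows by induction on the derived length.
\end{proof}

\begin{coro}\label{family}
A profinite subgroup of $K$ contains no infinite sequence $H_1,H_2,\ldots$ of pairwise commuting subgroups, each of which is virtually abelian but not abelian.
\end{coro}
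\begin{proof}
Suppose that it does. Let $A_i$ be an abelian normal subgroup of finite index in $H_i$, and replace $H_i$ by a subgroup which is minimal among the nonabelian ones containing $A_i$. All proper subgroups of the finite group $H_i/A_i$ are then abelian, so this group is metabelian (see \cite{mm}). Hence the closed group $P$ generated by all the $H_i$ has derived length at most $3$. By Corollary \ref{solvable}, it has an open abelian normal subgroup $P_0$.

Pick $a_i,b_i\in H_i$ with $[a_i,b_i]\neq1$. There are distinct indices $i,j,k$ such that $a_ia_j^{-1}$ and $b_ib_k^{-1}$ lie in $P_0$. Then $1=[a_ia_j^{-1},b_ib_k^{-1}]=[a_i,b_i]$, which is absurd.
\end{proof}

\subsection{The case where the group is profinite}

We now turn to Theorem B. The plan is the following. By Proposition \ref{width}, two elements of small norm generate a closed group whose commutator subgroup has small size. In a counterexample chosen by Lemma \ref{minimal}, any two such elements must therefore generate a virtually abelian group. We show that this last property already forces the whole group to be virtually abelian (Proposition \ref{pairs}).

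For a profinite subgroup $L$ of $K$, let $F(L)$ be the normal subgroup consisting of the elements of $L$ whose centralizer in $L$ is open.

\begin{lema}\label{center}
There is an open subgroup $V$ of $L$ such that $F(L)\cap V$ is central in $V$.
\end{lema}
\begin{proof}
Suppose that $F(L)\cap U$ is nonabelian for every open subgroup $U$. Then we can choose inductively noncommuting elements $a_i,b_i\in F(L)$ that centralize all those chosen before. The center of each group $\langle a_i,b_i\rangle$ has finite index, and this contradicts Corollary \ref{family}.

So $F(L)\cap U$ is abelian for some open normal subgroup $U$. Its closure $A$ is abelian and normal in $L$. By Proposition \ref{centralizer}, we may take $V=C_U(A)$.
\end{proof}

\begin{lema}\label{power}
Suppose that any two elements of $W_\varepsilon(L)$ generate a virtually abelian group. Then every $x\in W_\varepsilon(L)$ has a positive power in $F(L)$.
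\end{lema}
\begin{proof}
For $n\geq1$ and an open normal subgroup $U$ of $L$, let $B(n,U)$ be the closed group generated by the elements $ux^nu^{-1}$, with $u\in U$. It is normalized by $U$.

Suppose that some $B(n,U)$ is virtually abelian. Its intersection with a small enough open normal subgroup of $L$ is abelian, is normalized by $U$, and contains a positive power of $x$. By Proposition \ref{centralizer}, this power belongs to $F(L)$.

It remains to exclude the case where no $B(n,U)$ is virtually abelian. In that case, by Lemma \ref{thick}(2), each $B(n,U)$ contains two noncommuting elements of norm less than $\varepsilon$. Hence each $B(n,U)$ has a subgroup that is virtually abelian but not abelian.

Fix $(n,U)$. For every $u\in U$, the elements $x$ and $uxu^{-1}$ lie in $W_\varepsilon(L)$, so they generate a virtually abelian group. Thus the closed sets
$$\{u\in U:[x^m,ux^mu^{-1}]=1\},$$
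where $m$ ranges over the positive multiples of $n$, cover $U$. By Baire's theorem, one of them contains a coset $u_0U^*$, where $U^*\subset U$ is open and normal in $L$. Then $x^m$ commutes with the group $u_0B(m,U^*)u_0^{-1}$. As this group is normalized by $U^*$, it commutes with all of $B(m,U^*)$. Both groups are contained in $B(n,U)$.

Repeating this from $B_0=B(1,L)$, we obtain a decreasing sequence of groups $B_i$ of the form $B(n,U)$ and, for each $i\geq1$, a conjugate $D_i$ of $B_i$ that lies in $B_{i-1}$ and commutes with $B_i$. For $j>i$ we have $D_j\subset B_i$, so the $D_i$ commute pairwise. Each has a subgroup that is virtually abelian but not abelian, contrary to Corollary \ref{family}.
\end{proof}

\begin{prop}\label{pairs}
Let $L$ be a profinite subgroup of $K$. Suppose that, for some $\varepsilon>0$, any two elements of $W_\varepsilon(L)$ generate a virtually abelian group. Then $L$ is virtually abelian.
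\end{prop}
\begin{proof}
Let $V$ be given by Lemma \ref{center}, and let $Z$ be its center. By Lemma \ref{power}, every element of $W_\varepsilon(V)$ has finite order modulo $Z$. Lemma \ref{procyclic} then shows that $V/Z$ is periodic, and so it is locally finite by Proposition \ref{zelmanov}.

Thus the center of each finitely-generated subgroup of $V$ has finite index. By Schur's theorem, the commutator subgroup of each such group is finite. Hence $[V,V]$ is locally finite, and therefore countable by Proposition \ref{rank}. It follows that all conjugacy classes of $V$ are countable. The centralizers in $V$ are then closed and of countable index, so they are open. This means that $V\subset F(L)$. By the choice of $V$, it is abelian.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem B}]
Suppose that $K$ is profinite and not virtually abelian. By Lemma \ref{minimal}, there are a closed subgroup $L$, which is not virtually abelian, and $\eta>0$ such that all closed subgroups of $L$ of size at most $\eta$ are virtually abelian. Put $\varepsilon=\eta/(2c(2))$.

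Let $x,y\in W_\varepsilon(L)$, and let $T=\overline{\langle x,y\rangle}$. By Proposition \ref{width}, the group $T'$ has size at most $2c(2)\varepsilon=\eta$, so it is virtually abelian. By Corollary \ref{solvable}, the same is true of $T$, and hence of $\langle x,y\rangle$. Proposition \ref{pairs} now shows that $L$ is virtually abelian, a contradiction.
\end{proof}

\subsection{The case where the group is a connected Lie group}

Here we prove Theorem C, and then Theorem A for connected Lie groups. Let $G$ be a connected Lie group of dimension $d$, with Lie algebra $\mathfrak{g}$. Recall that $[G,G]$ is the connected Lie subgroup with Lie algebra $[\mathfrak{g},\mathfrak{g}]$. The following lemma is a form of van der Waerden's argument.

\begin{lema}\label{waerden}
Let $W$ be a thick subset of $G$. There exist $x_1,\ldots,x_d\in W$ such that the products $[x_1,g_1]\cdots[x_d,g_d]$, with $g_i\in G$, form a neighborhood of $1$ in $[G,G]$.
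\end{lema}
\begin{proof}
For fixed $x_1,\ldots,x_d$, this product is a smooth map $G^d\to[G,G]$. The image of its differential at the identity is $\sum_i(\Ad x_i-1)\mathfrak{g}$. The tuples for which this space is all of $[\mathfrak{g},\mathfrak{g}]$ form an open subset of $G^d$. If $X_1,\ldots,X_d$ is a basis of $\mathfrak{g}$ and $t\neq0$ is small, then $(\exp tX_1,\ldots,\exp tX_d)$ belongs to this subset, because $(\Ad\exp tX_i-1)\mathfrak{g}=[X_i,\mathfrak{g}]$. By Lemma \ref{thick}(2), the subset meets $W^d$.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem C}]
Let $\rho:G\to\Ham$ be a homomorphism. Lemma \ref{waerden}, applied to $W_\varepsilon(G)$, gives a neighborhood of $1$ in $[G,G]$ of size at most $2d\varepsilon$. So $\rho$ is continuous on $[G,G]$ for Hofer's metric, and hence for the $C^1$ topology by Proposition \ref{continuity}. Finally, a continuous action of a Lie group by smooth diffeomorphisms is smooth (see \cite[Chapter V]{mz}).

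Now suppose that $G=[G,G]$ and that $\rho$ takes values in $\Symp$. The normal subgroup $\rho^{-1}(\Sympo)$ is thick. By Lemma \ref{waerden}, it is open, so it equals $G$. Then $\rho(G)=[\rho(G),\rho(G)]$ lies in $\Ham$, and the first part applies.
\end{proof}

\begin{prop}\label{lie}
If the connected Lie group $G$ is an abstract subgroup of $\Ham$, then $G=SA$, where $S$ is compact, connected, and semisimple, and $A$ is abelian and commutes with $S$.
\end{prop}
\begin{proof}
We may assume that $D=[G,G]$ is nontrivial. We have just seen that the norm is continuous on $D$. Let $\Omega$ be a small closed ball around $1$ in exponential coordinates on $D$, containing no nontrivial subgroup, and let $\eta>0$ be the minimum of the norm on its boundary. The component $O$ of $1$ in $W_\eta(D)$ is open in $D$, is contained in the interior of $\Omega$, and is invariant under conjugation by $G$. We deduce two facts. First, every connected subgroup of $D$ contained in $W_\eta(D)$ is trivial. Second, $\Ad G$ is bounded on $[\mathfrak{g},\mathfrak{g}]$, since short segments of one-parameter subgroups stay inside $\Omega$ after conjugation.

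Thus $[\mathfrak{g},\mathfrak{g}]$ has an invariant scalar product, so it is the direct sum of its center and of a compact semisimple ideal $\mathfrak{s}$ of $\mathfrak{g}$. We have $\mathfrak{g}=\mathfrak{s}\oplus\mathfrak{a}$, where $\mathfrak{a}$ is the centralizer of $\mathfrak{s}$, and $[\mathfrak{a},\mathfrak{a}]$ is abelian. Let $S$ and $A$ be the corresponding connected Lie subgroups. They commute, $G=SA$, and $S$ is compact by Weyl's theorem.

Let $x\in W_{\eta/2}(A)$. The map $a\mapsto[x,a]$ is a continuous endomorphism of the connected abelian group $[A,A]$. Its image lies in $W_\eta(D)$, so it is trivial. By Lemma \ref{thick}(2), such elements $x$ generate a dense subgroup of $A$. Hence $[A,A]$ is central in $A$. The map $a\mapsto[x,a]$ is therefore a continuous homomorphism from all of $A$ to $D$, and the same argument shows that $A$ is abelian.
\end{proof}

\section{Locally compact abstract subgroups of $\Ham$}

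This section contains the proofs of Theorems A and D. We begin with compact groups, for which we recall two facts (see \cite[Chapter 9]{hm}). Let $K$ be a compact group, with identity component $K^0$. First, $K^0=SZ$, where $Z$ is the center of $K^0$ and $S=[K^0,K^0]$ is the quotient of a product of compact, simply connected, simple Lie groups by a totally disconnected central subgroup. Second, by a theorem of Lee, $K=K^0D$ for some profinite subgroup $D$.

\begin{prop}\label{compact}
Theorem A holds for compact groups.
\end{prop}
\begin{proof}
We keep the notation above. If the product defining $S$ has at least $k$ factors, then $S$ contains a torus of dimension $k$. By Proposition \ref{rank}, there are finitely many factors, so $S$ is a semisimple Lie group.

The group $D$ acts continuously on $S$ by conjugation. Since the automorphism group of $S$ is a Lie group, an open subgroup of $D$ centralizes $S$. By Proposition \ref{centralizer}, an open subgroup of $D$ centralizes $Z$. By Theorem B, we conclude that $D$ has an open abelian subgroup $D_1$ centralizing $K^0$. Then $A=ZD_1$ is abelian and commutes with $S$. The group $SA=K^0D_1$ is closed and has finite index, so it is open.
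\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem A}]
We use the local splitting theorem for locally compact groups (see \cite{gl}). It provides a compact subgroup $N$ of $G$, a connected Lie group $H$, and a continuous homomorphism $\varphi:H\to G$ whose image commutes with $N$, such that the map $N\times H\to G$, $(n,h)\mapsto n\varphi(h)$, is open. Dividing $H$ by the kernel of $\varphi$, we may assume that $\varphi$ is injective.

By Proposition \ref{compact}, $N$ has an open subgroup $S_1A_1$ of the required form. By Proposition \ref{lie}, $H=S_2A_2$ also has this form. Put $S=S_1\varphi(S_2)$ and $A=A_1\varphi(A_2)$. As a continuous homomorphic image of $S_1\times S_2$, the group $S$ is a compact, connected, semisimple Lie group. The group $A$ is abelian and commutes with $S$, and $SA=S_1A_1\varphi(H)$ is open in $G$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem D}]
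The group $\mathrm{U}(n)$ acts faithfully on $\C P^n$ by Hamiltonian diffeomorphisms, which gives one implication.

Conversely, let $K$ be a compact abstract subgroup of $\Ham$. By Theorem A, it has a subgroup $SA$ of finite index. The cardinality of $A$ is at most that of the continuum, and Proposition \ref{rank} bounds all its $p$-ranks by $r$. So the divisible hull of $A$ embeds in $(\Q/\Z)^r\oplus\R$, which is abstractly isomorphic to the torus $\T^r$. Let $j:A\to\T^r$ be an injective homomorphism. The group $S\cap A$ is central in $S$, hence finite, and $SA$ embeds in the compact Lie group
$$(S\times\T^r)/\{(z,j(z)^{-1}):z\in S\cap A\}.$$
Thus $SA$ has a faithful finite-dimensional unitary representation. The induced representation of $K$ has the same properties.
\end{proof}

\section{Abstract symplectic actions of $p$-adic Lie groups}

We finish with Theorem E. The argument is shorter than that for Theorem B, and needs no injectivity, because small open subgroups now have a bounded number of generators. More precisely, if $G$ is a $p$-adic Lie group, then there is an integer $d\geq1$ such that the open pro-$p$ subgroups topologically generated by $d$ elements form a basis of neighborhoods of $1$ (see \cite{ddms}).

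\begin{lema}\label{generators}
Let $W$ be a thick subset of $G$. Every neighborhood of $1$ contains an open pro-$p$ subgroup that is topologically generated by $d$ elements of $W$.
\end{lema}
\begin{proof}
By Lemma \ref{thick}(2), we can choose a small open pro-$p$ subgroup $U$, with $d$ topological generators, in which $W\cap U$ is dense. The Frattini subgroup of $U$ is open, and a tuple generates $U$ as soon as it does so modulo this subgroup. So the generators can be taken in $W$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem E}]
Let $\rho:G\to\Ham$ be a homomorphism. By Lemma \ref{generators}, there are compact open subgroups $U_1\supset U_2\supset\cdots$ such that $U_n$ is topologically generated by $d$ elements of norm less than $1/n$. By Proposition \ref{width}, the closed group $U_n'$ has size at most $2c(d)/n$. Proposition \ref{chain} shows that $\rho(U_n')$ is trivial for large $n$. This proves (1).

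Now suppose that the Lie algebra of $G$ is perfect, and let $\rho:G\to\Symp$ be a homomorphism. For every compact open subgroup $U$, the group $U'$ is open. Indeed, the Lie algebra of $U/U'$ is an abelian quotient of that of $G$, so it vanishes.

The normal subgroup $N=\rho^{-1}(\Sympo)$ is thick. Choose a compact open subgroup $U$ topologically generated by $d$ elements of $N$. By Proposition \ref{width}, $U'\subset N$. Next, choose an open subgroup $V$ of $U'$ with $d$ topological generators. By the same proposition, each element of $V'$ is a finite product of commutators of elements of $N$, so $\rho(V')\subset\Ham$. The argument for (1), applied to $V'$, gives an open subgroup $V_1$ with $\rho(V_1')$ trivial. As $V_1'$ is open in $G$, this proves (2).

Finally, the Lie algebra of $\mathrm{SO}(3,\Q_p)$ is simple, so any homomorphism from this group to $\Symp$ has open kernel. If the quadratic form is anisotropic, the group is compact and the kernel has finite index. If it is isotropic, the group is $\mathrm{PGL}(2,\Q_p)$, and each of its nontrivial normal subgroups contains $\mathrm{PSL}(2,\Q_p)$, which has finite index.
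\end{proof}

\end{document}
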